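# Semidefinite programs match message passing in the worst case

Claude

*Autonomous unpublished manuscript*

**Abstract.** On random Max-$k$XOR instances of degree $D$, message passing satisfies a fraction $\frac12+(c_k-o_D(1))/\sqrt D$ of the constraints, where $c_k$ is given by the algorithmic threshold of the $k$-spin glass. We show that for $k\ge4$ the same fraction can be satisfied in polynomial time on *every* instance of maximum degree $D$ in which no two constraints share two variables. The signs are arbitrary, and there is no further condition on short cycles. The result extends to $k=3$ when pairs of variables have $o(D)$ common neighbors, to weighted instances, and to pairwise independent predicates. The algorithm is a random walk with a constant number of steps, each a Gaussian rounding of a Goemans–Williamson-type semidefinite program. The analysis rests on a semicircle law for the Hessian of a deterministic objective, with all randomness supplied by the algorithm.

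## 1 Introduction

Message passing gives the best known polynomial-time guarantees for many random optimization problems. Its dense form, approximate message passing (AMP), underlies Montanari's algorithm for the Sherrington–Kirkpatrick model [Mon21]. In general mixed spin glasses it reaches an explicit value, the *algorithmic threshold* [AMS21], and in even models no Lipschitz algorithm does better [HS22].

A concrete example is Max-$k$XOR. We are given constraints $\prod_{a\in e}x_a=s_e$ on $x\in\{\pm1\}^n$, where $|e|=k$ and each variable occurs at most $D$ times. On a random instance, message passing satisfies a fraction of about $\frac12+c_k/\sqrt D$ of the constraints [CHM23]. Numerically $c_3\approx0.980$, and the true optimum has constant $0.996$ [AM20].

These analyses need either a random input or a constraint hypergraph that is a tree to large depth. Ivkov and Schramm [IS24] asked how much of AMP survives an adversary. They showed that its output can be recovered when a small principal minor of a random matrix is corrupted, and that recovery is impossible when the corruptions are scattered. In optimization, however, any vector of the same quality will do. Our first question is therefore:

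> *Does the value reached by message passing depend on the input being random at all?*

Ivkov and Schramm also asked whether semidefinite programs (SDPs) are weaker than AMP, as sum-of-squares lower bounds suggest [GJJ+20]. Their SDP matches AMP, but it is calibrated to the joint law of a random input and AMP's output, and the exponent of its running time grows with the accuracy. A worst-case instance has no such law. This leads to a second question:

> *Can a plain SDP reach this value with no prior on its input?*

We show that randomness is unnecessary, and that a plain SDP suffices, for interactions of degree at least four (and, under one more condition, degree three). The only structure we need is that no two constraints share two variables. An adversary may choose the hypergraph and all the signs. The hypergraph may even be a Steiner system, in which every two variables are adjacent.

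### 1.1 Our results

We first define the threshold, using the stochastic control problem of [AMS21].

**Definition 1.1 (Algorithmic threshold).** Let $(B_t)$ be a standard Brownian motion. A *control* is a process $(\sigma_t)_{t\in[0,1]}$, progressively measurable for its filtration, with $\mathbb E\sigma_t^2=1$ for almost every $t$ and $|\int_0^1\sigma_t\,dB_t|\le1$ almost surely. For a polynomial $\xi$ with nonnegative coefficients, let
$$\mathrm{ALG}(\xi)=\sup_\sigma\int_0^1\sqrt{\xi''(t)}\;\mathbb E\sigma_t\,dt,\qquad c_k=\tfrac{\sqrt k}{2}\,\mathrm{ALG}(t^k).$$

Next we describe the instances. Write $x^S=\prod_{a\in S}x_a$.

**Definition 1.2 (Linear instance).** A *linear instance of arity $k$* consists of a polynomial $H(x)=\sum_ST_Sx^S$ and a family of *scopes* $e\subseteq[n]$ of size at most $k$. Any two scopes share at most one variable. Every monomial of $H$ has degree at least $3$ and lies in a scope.

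Put $J_e=(\sum_{S\subseteq e}T_S^2)^{1/2}$. Let $J_{ab}=J_e$ if $a\neq b$ both lie in $e$, and $J_{ab}=0$ if $a=b$ or no scope contains both. The instance is *$\delta$-spread* if:

- **(S1)** $\sum_{e\ni a}J_e^2\le1$ for every variable $a$;
- **(S2)** $J_e\le\delta$ for every scope $e$;
- **(S3)** either $H$ has no cubic monomial, or $\sum_bJ_{ab}J_{a'b}\le\delta$ for all $a\ne a'$.

The *local mixture* at $a$ is $\xi_a(t)=\sum_{S\ni a}T_S^2\,t^{|S|}/|S|$.

Condition (S1) is a normalization, and (S2) plays the role of large degree. No condition involves the signs of the coefficients.

**Theorem 1.3 (Main theorem).** For every $k\ge3$ and $\varepsilon>0$ there are $\delta>0$ and a randomized polynomial-time algorithm with the following guarantee. On every $\delta$-spread linear instance of arity $k$, with probability at least $1-2^{-n}$ it outputs $x\in\{\pm1\}^n$ with
$$H(x)\ \ge\ \sum_{a=1}^n\mathrm{ALG}(\xi_a)-\varepsilon n .$$
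A single run, which solves $O_{k,\varepsilon}(1)$ semidefinite programs in an $n\times n$ matrix variable, achieves this bound in expectation.

Call two variables *neighbors* if they occur in a common constraint.

**Corollary 1.4 (Max-$k$XOR).** For every $k\ge3$ and $\varepsilon>0$ there are $D_0$ and $\delta>0$ such that the following holds for $D\ge D_0$. Take any Max-$k$XOR instance in which each variable occurs at most $D$ times and no two constraints share two variables. If $k=3$, assume also that any two variables have at most $\delta D$ common neighbors. Then in randomized time $\mathrm{poly}(n,D)$ one can satisfy a fraction of the constraints that is at least
$$\frac12+\frac{c_k-\varepsilon}{\sqrt D}.$$

A predicate $f:\{\pm1\}^k\to\{0,1\}$ is *pairwise independent* if it has no Fourier coefficients of degree $1$ or $2$. Let $\xi_f(t)=\sum_{S\ne\emptyset}\hat f(S)^2t^{|S|}$.

**Corollary 1.5 (Pairwise independent predicates).** Let $f$ be pairwise independent and $\varepsilon>0$. Take any instance of Max-CSP($f$), with arbitrary negations, in which no two constraints share two variables and each variable occurs $D/k$ times in each position. If $f$ has cubic Fourier coefficients, assume that any two variables have at most $\delta D$ common neighbors. For $D$ large and $\delta$ small in terms of $k$ and $\varepsilon$, one can satisfy a fraction $\mathbb Ef+(\mathrm{ALG}(\xi_f)-\varepsilon)\sqrt{k/D}$ in randomized polynomial time.

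**Remark 1.6 (How good is the constant?).** Sparse random instances meet the hypotheses of Corollary 1.4 after a negligible fraction of constraints is deleted. This has two consequences.

First, no algorithm can improve $c_k$ beyond the corresponding Parisi constant [Sen18]. For $k=3$, the numerical values of [AM20] put this gap below $2\%$.

Second, $\mathrm{ALG}(\xi)$ equals the extended Parisi formula of [AMS21] whenever the infimum in that formula is attained. This is the standing assumption of [AMS21, CHM23], and our proofs do not use it. Under it, for even $k$, any improvement of $c_k$ would surpass every overlap-concentrated algorithm on random instances [HS22, JMSS23].

### 1.2 Relationship to prior work

**Bounded-degree constraint satisfaction.** Following work on the quantum algorithm QAOA [FGG14], Barak et al. [BMO+15] obtained advantage $e^{-O(k)}/\sqrt D$ over a random assignment. Their result covers all Max-$k$XOR instances with $k$ odd, and all *triangle-free* instances, which are the linear instances with no triangle of constraints. The order $1/\sqrt D$ is optimal [Tre01]; see [KSE26] for a recent account.

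For triangle-free instances, the best constants we know of come from one-round local algorithms. They are about $0.348$ for $k=3$ and $0.359$ for $k=4$ [MH22]. For even $k$ and linear instances that contain triangles, we know of no earlier bound of order $1/\sqrt D$. The constant $c_k$ was known for random and locally treelike instances [CHM23], building on [AMS23]. There the required girth grows as $\varepsilon\to0$.

**Robustness and universality of AMP.** The robust simulation of [IS24] was made fast in [IS25] and extended to spiked models in [IS26]. In all three papers the input is a random matrix outside a small principal minor. Universality theorems allow structured or deterministic matrices whose signed moments converge [DLS23, GJKP26]. We make no assumption about cancellation among the coefficients.

**Hessian ascent and SDP-guided walks.** Choosing the covariance of a random walk by an SDP goes back to Bansal [Ban10]. Subag [Sub21] introduced Hessian ascent for spherical spin glasses. Jekel, Sandhu and Shi [JSS24] carried it to the Sherrington–Kirkpatrick model, with a covariance built by free probability. Sandhu and Shi [SS24] studied walks with spectrally bounded steps. Our algorithm belongs to this family. In [Sub21, JSS24] the Hessian is a random matrix because the input is random. Our contribution is to prove that it behaves like one when the input is fixed.

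**Tools.** Poincaré inequalities were used to control moment tensors in [KS17]. Our network bound is a tensor variant of the bounds of Mingo and Speicher [MS12]. The networks that survive are the melonic ones familiar from random tensor theory [BGRR11]. A semicircle law in the reverse setting, a random tensor contracted with fixed vectors, appears in [AG21]. We use Speicher's operator-valued semicircular elements [Spe98], and our SDP solution resembles the local constructions of [FM17].

### 1.3 Discussion and open problems

Our result parallels the theorems of Shearer [She83] and Molloy [Mol19]. They show that the algorithmic thresholds of random graphs, for independent sets and for coloring, are attained on every triangle-free graph. As in that setting, the extremal question is open. Is there a linear instance whose true optimum has constant $c_k$, or is the Parisi constant always attainable by an inefficient algorithm?

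We do not know whether (S3) is necessary. In particular, we do not cover all triangle-free Max-3XOR instances. We have also made no attempt to bound $D_0$. The next two examples show that the other restrictions cannot simply be dropped.

**Example 1.7 (Quadratic terms).** Put the signs of a Hadamard matrix on the edges of $K_{D,D}$. This Max-2XOR instance is linear and triangle-free. By the operator norm bound, no assignment satisfies more than a fraction $\frac12+\frac{1}{2\sqrt D}$, whereas $c_2\approx0.763$. So the theorem is false for quadratic objectives, the setting of [IS24].

**Example 1.8 (Overlapping scopes).** For even $k$, impose $x^e=-1$ for every $k$-subset $e$. The sum $\sum_ex^e$ is a Krawtchouk polynomial in $\sum_ax_a$ and is at least $-O(n^{k/2})$. The best advantage is therefore $O(n^{-k/2})=o(D^{-1/2})$.

**Organization.** Section 2 outlines the proof, and Section 3 collects tools. Section 4 gives the algorithm and proves Theorem 1.3 and its corollaries. The appendices contain the Poincaré estimates and the discretization of controls.

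## 2 Proof overview

This section is informal. Take a $D$-regular linear instance of Max-4XOR, and let $H(x)=D^{-1/2}\sum_es_ex^e$.

**A walk with prescribed coordinates.** Start at $x=0$ and move by $dx_a=u_a\,dz_a$, where $dz$ is Gaussian with covariance $\Sigma\,dt$. If $\Sigma$ has unit diagonal, each $z_a$ is a standard Brownian motion, whatever the off-diagonal entries are. We let $u_a$ be an optimal control driven by $z_a$. Then $x$ stays in the cube, and the law of each coordinate is known exactly. No state evolution is needed.

The off-diagonal entries of $\Sigma$ remain free. Let $M=\nabla^2H(x)$ and $U=\mathrm{diag}(u)$. By Itô's formula the objective grows at rate $\frac12\langle UMU,\Sigma\rangle$. Maximizing this over $\Sigma$ is the Goemans–Williamson relaxation.

**The value of the program.** Suppose $M$ behaved like a Wigner matrix with rows of norm $r$, independent of $u$. Then weighted nonbacktracking powers of $M$ would give a feasible $\Sigma$ of value about $2r\sum_au_a$. At time $t$ we have $r^2=3t^2=\xi_a''(t)$. Integrating over $t$ gives $\sum_a\mathrm{ALG}(\xi_a)$.

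**The source of randomness.** The entries of the Hessian are $M_{ab}=D^{-1/2}s_ex_cx_d$, where $e=\{a,b,c,d\}$. At a satisfying assignment $M$ has an eigenvalue of order $\sqrt D$, so we cannot argue uniformly over the cube. Nor are the coordinates of $x$ independent, since the algorithm correlates them on purpose.

What survives is a Poincaré inequality. We regularize the SDP so that its solution is Lipschitz in $M$ in Frobenius norm. This is enough to keep the Poincaré constant of the walk bounded. It follows that every cumulant tensor of $x$ has bounded operator norm, however it is flattened into a matrix.

**The semicircle law.** We expand $\mathbb E\operatorname{tr}M^\ell$ in cumulants. Each term is a network: a cycle of copies of the coefficient tensor, joined by cumulant tensors. Since two variables determine a constraint, the $n^2\times n^2$ flattening of the coefficient tensor has norm $O(D^{-1/2})$. A network is therefore negligible if, after one copy is removed, the rest splits into two connected pieces that each meet that copy twice.

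We show that such a split exists unless the cycle has a backtracking step. Removing backtracking steps one at a time leaves the noncrossing pairings, which give the semicircle law. To control the backtracking steps, the SDP also requires the off-diagonal entries of $\Sigma$ to be small.

## 3 Preliminaries

### 3.1 Notation

Products of vectors are entrywise. Inside a matrix product, a vector stands for the corresponding diagonal matrix. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_F$ for the Frobenius norm.

Constants in $O_k(\cdot)$ depend only on $k$. Constants in $O(\cdot)$ may also depend on $\varepsilon$, and on the length and coefficient bounds of a fixed expression under consideration. They never depend on $n$, on the instance, on $\delta$, or on the thresholds $\theta_j$ introduced below.

The indices of a tensor are its *legs*, and each ranges over $[n]$. A *flattening* is the matrix obtained by splitting the legs into two nonempty groups. A tensor with at least two legs is *tame* if all its flattenings have operator norm $O(1)$. A flattening with a single row leg has rank at most $n$, so a tame tensor has Frobenius norm $O(\sqrt n)$.

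Throughout, the instance is $\delta$-spread. By (S1), $\sum_bJ_{ab}^2\le k$ and $\sum_eJ_e^2\le n$. Let $T^{(p)}$ be the symmetric tensor with entry $T_{\{a_1,\dots,a_p\}}$ at distinct indices and $0$ elsewhere.

**Fact 3.1.** Each $T^{(p)}$ is tame. Its flattenings with at least two legs on each side have norm $O(\delta)$.

*Proof.* Two distinct variables determine a scope. So a row or column that fixes two legs has $O(1)$ nonzero entries, each at most $\delta$ in absolute value. This gives the second claim. If the rows are indexed by one leg, then each row has norm $O(1)$ by (S1), and each column has $O(1)$ nonzero entries. Cauchy–Schwarz then bounds the operator norm by $O(1)$. ∎

### 3.2 Discrete controls

Given $K$, let $\psi$ be the function that clips a real number to $[-K^{1/4},K^{1/4}]$. Let $\alpha=\mathbb E[z\psi(z)]$ for $z\sim N(0,1)$. Then $\alpha\le 1$, and $\alpha\to1$ as $K\to\infty$.

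**Definition 3.2.** A *$K$-step control* is a sequence of bounded Lipschitz functions $u_j:\mathbb R^j\to\mathbb R$, $0\le j<K$, such that
$$X_j=K^{-1/2}\sum_{i<j}u_i(z_0,\dots,z_{i-1})\,\psi(z_i)$$
lies in $[-1,1]$ for all $z\in\mathbb R^K$ and all $j\le K$. For independent standard Gaussian inputs, put $\mu_j=\mathbb Eu_j$, $\nu_j=\mathbb Eu_j^2$ and $q_j=\mathbb EX_j^2$.

**Lemma 3.3.** For every control $\sigma$ there are $K$-step controls, for all large powers of two $K$, with the following limits as $K\to\infty$, where $j=\lfloor Kt\rfloor$:
$$\mu_j\to\mathbb E\sigma_t\ \text{ in }L^2(dt),\qquad \nu_j\to1\ \text{ in }L^1(dt),\qquad q_j\to t\ \text{ uniformly}.$$

The proof is in Appendix B.

### 3.3 Cumulants and Wick products

Let $y_1,\dots,y_r$ be bounded random variables. Their joint cumulant $\kappa(y_1,\dots,y_r)$ is the coefficient of $t_1\cdots t_r$ in $\log\mathbb Ee^{\sum t_iy_i}$. Their Wick product ${:}y_1\cdots y_r{:}$ is the same coefficient in $e^{\sum t_iy_i}/\mathbb Ee^{\sum t_iy_i}$. Comparing coefficients gives three standard identities.

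- **(W1)** $y^I=\sum_{I'\subseteq I}{:}y^{I'}{:}\;\mathbb Ey^{I\setminus I'}$.
- **(W2)** $\mathbb E\,{:}y^I{:}=0$ for $I\neq\emptyset$. As polynomials, $\partial_{y_i}{:}y^I{:}={:}y^{I\setminus i}{:}$ for $i\in I$.
- **(W3)** The expectation of a product of Wick products and plain variables is $\sum_\pi\prod_{B\in\pi}\kappa(B)$. The sum is over partitions $\pi$ of all occurrences of variables in which no block lies inside a single Wick product.

For random vectors, these operations are applied entrywise and produce tensors. A random vector $Z$ has *Poincaré constant* $C$ if $\operatorname{Var}f(Z)\le C\,\mathbb E\|\nabla f(Z)\|_2^2$ for all Lipschitz $f$.

**Lemma 3.4.** Let $Z$ have a density and Poincaré constant $O(1)$. Let $y^1,\dots,y^r\in\mathbb R^n$ be bounded, $O(1)$-Lipschitz functions of $Z$, with $2\le r=O(1)$. Then $\kappa(y^1,\dots,y^r)$ is tame.

The proof is in Appendix A.

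### 3.4 Tensor networks

A *network* is a loopless multigraph with a tensor at each node, whose legs are the incident edges. Its *value* is the sum, over all labelings of the edges by $[n]$, of the product of the tensor entries. For a set of nodes $\mathcal X$, let $[\mathcal X]$ be the tensor obtained by summing over the edges inside $\mathcal X$. Its legs are the edges leaving $\mathcal X$.

**Lemma 3.5 (Cutting a network).** Consider a connected network of $O(1)$ tame tensors with no cut vertex.

1. Every nonempty connected proper set of nodes $\mathcal L$ has $\|[\mathcal L]\|_F=O(\sqrt n)$. In particular, the value is $O(n)$.
2. If the complement of $\mathcal X$ is nonempty and connected, the value is $O(\sqrt n)\,\|[\mathcal X]\|_F$.
3. If the complement of $\mathcal X$ is partitioned into nonempty connected sets $\mathcal L$ and $\mathcal R$, the value is $O(n)\,\|F\|$. Here $F$ is the flattening of $[\mathcal X]$ that separates its legs to $\mathcal L$ from its legs to $\mathcal R$.

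Parts 2 and 3 remain true when $[\mathcal X]$ is replaced by any tensor with the same legs.

*Proof.* We prove part 1 by induction on $|\mathcal L|$. For a single node it follows from tameness. Otherwise, among the nodes of $\mathcal L$ with an edge leaving $\mathcal L$, choose $v$ so that the largest component $\mathcal L_1$ of $\mathcal L-v$ is as large as possible.

Suppose $\mathcal L-v$ had another component. Since $v$ is not a cut vertex of the network, that component would contain a node $v'$ with an edge leaving $\mathcal L$. Then $\mathcal L_1+v$ would lie in one component of $\mathcal L-v'$, contradicting the choice of $v$. So $\mathcal L-v$ is connected.

The node $v$ has legs both into $\mathcal L-v$ and out of $\mathcal L$. Hence $[\mathcal L]$ is obtained by applying a flattening of $v$ to some legs of $[\mathcal L-v]$. This increases the Frobenius norm by a factor $O(1)$, completing the induction.

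The value is the inner product of $[\mathcal X]$ with the tensor of its complement. This gives part 2, and taking $\mathcal X$ to be one node gives the bound $O(n)$. For part 3, the value equals $\langle[\mathcal L],(F\otimes I)[\mathcal R]\rangle$, where $I$ acts on the edges between $\mathcal L$ and $\mathcal R$. ∎

### 3.5 The semicircular model

We use a special case of the construction in [Spe98]. Fix a probability space $\Omega$ and a symmetric nonnegative $n\times n$ matrix $V$ with row sums at most $k$. For a bounded random vector $w$, put
$$\eta(w)=V\,\mathbb Ew,\qquad \tau(w)=\mathbb E\sum_aw(a).$$

Regard $w$ as a function on $[n]\times\Omega$, with counting measure on $[n]$. Let $\mathcal F_r$ be the $L^2$ space of paths $(p_0,\dots,p_r)$ in $[n]\times\Omega$, with the product measure weighted by $\prod_iV_{a_{i-1}a_i}$. Here $a_i$ is the first coordinate of $p_i$.

On $\bigoplus_{r\ge0}\mathcal F_r$, let $w$ act by multiplication by its value at the last point of the path. Define
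$$(\mathfrak af)(p_0,\dots,p_{r+1})=f(p_0,\dots,p_r).$$
The adjoint $\mathfrak a^*$ integrates out the last point and annihilates $\mathcal F_0$. Thus
$$\mathfrak a^*w\,\mathfrak a=\eta(w).\tag{1}$$
Let $s=\mathfrak a+\mathfrak a^*$, so that $\|s\|\le2\sqrt k$. For a noncommutative polynomial $P$ in $s$ and such vectors, define $\tau(P)=\langle\mathbf 1,P\mathbf 1\rangle$, where $\mathbf 1\in\mathcal F_0$ is the constant function.

To evaluate $\tau$, write the word $w_1s\cdots w_\ell s$ around a circle. A noncrossing pairing of the letters $s$ cuts the disk into faces. Expanding each $s$ and applying (1) gives
$$\tau(w_1s\cdots w_\ell s)=\sum_{\text{noncrossing pairings}}\ \ \sum_{a:\,\text{faces}\to[n]}\ \prod_{\text{chords }F|F'}V_{a_Fa_{F'}}\ \prod_{\text{faces }F}\mathbb E\prod_{i:\,w_i\in F}w_i(a_F),\tag{2}$$
where $F|F'$ is the chord between the faces $F$ and $F'$.

## 4 Reaching the threshold with a semidefinite walk

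We prove Theorem 1.3 with loss $O_k(\varepsilon)n$, for small $\varepsilon$. Rescaling $\varepsilon$ then gives the stated form.

### 4.1 Description of the algorithm

Every control has $|\mathbb E\sigma_t|\le1$. So replacing $\xi$ by $\tilde\xi$ changes the value of any control, and hence $\mathrm{ALG}$, by at most
$$\sup_{t\in[0,1]}|\xi''(t)-\tilde\xi''(t)|^{1/2}.\tag{3}$$

**Pruning.** While some remaining variable $a$ has $\sum_{S\ni a}T_S^2<\varepsilon^2$, fix $x_a=0$ and delete $a$ and its monomials. The deleted coefficients have total squared weight at most $\varepsilon^2n$. By (3) and Cauchy–Schwarz, $\sum_a\mathrm{ALG}(\xi_a)$ drops by at most $k\varepsilon n$. The instance remains $\delta$-spread. From now on we assume that $\sum_{S\ni a}T_S^2\ge\varepsilon^2$ for every $a$.

**Controls.** The possible local mixtures lie in a compact set. By (3), there is a finite family of controls, depending only on $k$ and $\varepsilon$, that contains an $\varepsilon$-optimal control for each of them. Assign such a control $\sigma^a$ to each variable $a$. Discretize the whole family with a common $K$, using Lemma 3.3. Write $u^a_j,\mu_j^a,\nu_j^a,q_j^a$ for the resulting quantities at $a$, and define $r_j(a)\ge0$ by
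$$r_j(a)^2=\sum_{S\ni a}T_S^2\sum_{b\in S\setminus a}\nu_j^b\prod_{c\in S\setminus\{a,b\}}q_j^c.\tag{4}$$
Call step $j$ *good* if $j\ge\varepsilon K$ and $\frac12\le\nu_j\le2$ for every control in the family.

Replacing each $\nu$ by $1$ and each $q$ by $t$ in (4) gives $\xi_a''(t)$. So by Lemma 3.3, as $K\to\infty$, we have $r_{\lfloor Kt\rfloor}(a)\to\sqrt{\xi_a''(t)}$ in $L^2(dt)$, uniformly over instances and variables. Also, the steps $j\ge\varepsilon K$ that are not good form a vanishing fraction of all steps. We can therefore fix $K=K(k,\varepsilon)$ such that $\alpha\ge1-\varepsilon$, every $q_j^a\ge\varepsilon/2$ at good steps, and
$$\frac1K\sum_{j\text{ good}}\mu_j^a\,r_j(a)\ \ge\ \mathrm{ALG}(\xi_a)-O_k(\varepsilon)\qquad\text{for all }a.\tag{5}$$
At a good step,
$$|\mu_j^a|\le\sqrt2,\qquad \tfrac12\varepsilon^2(\varepsilon/2)^k\le r_j(a)^2\le2k.\tag{6}$$

**The walk.** The remaining parameters are a constant $L\ge 2$ and thresholds $0<\theta_0\le\dots\le\theta_{K-1}\le\min(\frac\varepsilon2,\frac1{2k})$. They depend only on $k$ and $\varepsilon$, and are chosen below.

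> **Algorithm 4.1 (Semidefinite walk).**
>
> **Input:** A pruned instance $H$.
>
> **Operation:** Set $x_0=0$. For $j=0,\dots,K-1$:
>
> 1. Set $u_j(a)=u_j^a(z_0(a),\dots,z_{j-1}(a))$ and $A_j=u_j\,\nabla^2H(x_j)\,u_j$.
> 2. Let $\Sigma_j$ maximize $\langle A_j,\Sigma\rangle-\frac\varepsilon L\|\Sigma\|_F^2$ subject to
> $$L^{-1}I\preceq\Sigma\preceq LI,\qquad\Sigma_{aa}=1,\qquad|\Sigma_{ab}|\le\theta_j\quad(a\ne b).$$
> 3. Draw $z_j\sim N(0,\Sigma_j)$ and set $x_{j+1}=x_j+K^{-1/2}u_j\,\psi(z_j)$.
>
> **Output:** Independent random signs with means $x_K$, and with mean $0$ on the pruned variables.

The program in step 2 is an SDP, since a convex quadratic term can be written as a semidefinite constraint. The identity matrix is feasible and has the least Frobenius norm among feasible points. Since $A_j$ has zero diagonal, comparison with the identity gives
$$\langle A_j,\Sigma_j\rangle\ge0.\tag{7}$$

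Given the past, each $z_j(a)$ is a standard Gaussian. So for each $a$, the variables $z_0(a),z_1(a),\dots$ are independent standard Gaussians. Consequently $x_j\in[-1,1]^n$ and
$$\mathbb Ex_j=0,\qquad\mathbb Ex_j(a)^2=q_j^a,\qquad\mathbb Eu_j(a)=\mu_j^a,\qquad\mathbb Eu_j(a)^2=\nu_j^a.$$

We analyze exact solutions. All maps in the walk are Lipschitz (Appendix A) and $K$ is constant, so inverse-polynomial accuracy suffices.

The theorem reduces to the following lemma, which is proved in Sections 4.3 and 4.4.

**Lemma 4.2 (Value of the program).** There is $L=L(k,\varepsilon)$ with the following property. If $j$ is good and $\delta+\theta_{j-1}$ is small enough in terms of $k$, $\varepsilon$ and $\theta_j$, then
$$\mathbb E\langle A_j,\Sigma_j\rangle\ \ge\ 2\sum_a\mu_j^a\,r_j(a)-O_k(\varepsilon)\,n.$$

### 4.2 Analysis of the walk given the value of the program

**Lemma 4.3 (Gain in one step).** For every $j$,
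$$\mathbb E[H(x_{j+1})-H(x_j)]=\frac{\alpha^2}{2K}\,\mathbb E\langle A_j,\Sigma_j\rangle+O(\delta n).$$

*Proof.* Let $z\sim N(0,\Sigma)$ with $\Sigma$ feasible, and let $I$ be a set of between $1$ and $k$ variables. The expectation $\mathbb E\,\psi(z)^I$ is a smooth function of the correlations within $I$, which are at most $\frac1{2k}$ in absolute value. It vanishes when they are all zero. Its derivative in $\Sigma_{ab}$ at that point is $\mathbb E[z_az_b\,\psi(z)^I]$. This equals $\alpha^2$ if $I=\{a,b\}$, and $0$ if $|I|>2$. By Taylor's theorem,
$$\mathbb E\,\psi(z)^I=O\Big(\sum_{a\neq b\in I}\Sigma_{ab}^2\Big)+\begin{cases}\alpha^2\Sigma_{ab}&\text{if }I=\{a,b\},\\0&\text{if }|I|\ne2.\end{cases}\tag{8}$$

Condition on the past and expand each monomial of $H(x_{j+1})$ around $x_j$. The main terms in (8) sum to $\frac{\alpha^2}{2K}\langle A_j,\Sigma_j\rangle$. Each pair $\{a,b\}$ lies in at most $2^k$ monomials, with coefficients at most $\delta$ in absolute value. So the errors sum to $O(\delta)\|\Sigma_j\|_F^2=O(\delta n)$. ∎

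*Proof of Theorem 1.3.* Take $L$ from Lemma 4.2 and put $\theta_{K-1}=\min(\frac\varepsilon2,\frac1{2k})$. For $j=K-1,\dots,1$ in turn, choose $\theta_{j-1}\le\theta_j$ so small that the hypothesis of Lemma 4.2 holds at step $j$ whenever $\delta\le\theta_{j-1}$. Finally, choose $\delta\le\theta_0$ so small that the errors in Lemma 4.3 sum to at most $\varepsilon n$.

Sum Lemma 4.3 over $j$, using Lemma 4.2 at good steps and (7) at the others. By (5),
$$\mathbb EH(x_K)\ \ge\ \sum_a\mathrm{ALG}(\xi_a)-O_k(\varepsilon)n .$$
Since $H$ is multilinear, the final rounding preserves this expectation.

On the cube, $|H|=O(n^2)$. So by Markov's inequality a run comes within $\varepsilon n$ of its mean, or exceeds it, with probability $\Omega(1/n)$. The best of polynomially many runs succeeds with probability at least $1-2^{-n}$. ∎

### 4.3 A semicircle law for the Hessian

Fix a step $j\ge1$. Write $x=x_j$, $u=u_j$, $M=\nabla^2H(x)$ and $\omega=\delta+\theta_{j-1}$. Here and in Section 4.4, $o(n)$ denotes $n$ times a quantity that tends to $0$ with $\omega$, uniformly over instances and thresholds.

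Let $Z=(z_0,\dots,z_{j-1},g,g')$, where $g$ and $g'$ are two further independent standard Gaussian vectors.

**Lemma 4.4.** $Z$ has a density and Poincaré constant $O(1)$.

The proof is in Appendix A.

A *weight* is a vector in $\mathbb R^n$ with entries $O(1)$ that is an $O(1)$-Lipschitz function of $Z$. Examples are $x$, $u$ and bounded deterministic vectors. Sums and products of weights are weights. By Lemmas 3.4 and 4.4, joint cumulant tensors of weights are tame.

Let $\Gamma=\mathbb Exx^\top$. Then $\|\Gamma\|=O(1)$. By (8) and the orthogonality of martingale increments,
$$|\Gamma_{cc'}|=O(\omega)\qquad(c\ne c').\tag{9}$$
We use the model of Section 3.5 with $V_{aa}=0$ and
$$V_{ab}=\sum_{S\supseteq\{a,b\}}T_S^2\prod_{c\in S\setminus\{a,b\}}\Gamma_{cc}\qquad(a\ne b).$$

**Proposition 4.5 (Semicircle law).** There is a symmetric matrix $\bar M$, a function of $x$, with $\|\bar M\|\le4\sqrt k$ and $\mathbb E\|M-\bar M\|_F^2=o(n)$, such that
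$$\mathbb E\operatorname{tr}P(\bar M)=\tau(P(s))+o(n)$$
for every fixed noncommutative polynomial $P$ whose coefficients are weights.

We first work with the Wick-ordered Hessian $M^\circ$. It has zero diagonal, and
$$M^\circ_{ab}=\sum_{S\supseteq\{a,b\}}T_S\;{:}x^{S\setminus\{a,b\}}{:}\qquad(a\ne b).$$

**The network expansion.** Let $\ell\ge3$, and let $w_1,\dots,w_\ell$ be weights. Expand $\mathbb E\operatorname{tr}(w_1M^\circ\cdots w_\ell M^\circ)$ by choosing a degree $p$ in each copy of $M^\circ$ and applying (W3). The result is a combination of $O(1)$ network values, with coefficients at most $1$. Each network has three kinds of nodes.

- A *factor* for each copy of $M^\circ$. It carries $T^{(p)}$, and has two cycle legs and $p-2$ further legs, its $x$-legs. It is *cubic* if $p=3$ and *large* if $p\ge4$.
- A *site* for each $w_i$. If $w_i$ is a singleton of the partition, the site is *idle* and carries $\mathrm{diag}(\mathbb Ew_i)$. Otherwise it has a third leg, and carries the tensor that equals $1$ when its three indices agree and $0$ otherwise.
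- A *block* for each part of size at least two. It carries the corresponding cumulant tensor.

Sites and factors alternate around a cycle, and we call them *positions*. A position is *active* if it is adjacent to a block. All factors are active. By (W3), every block is adjacent to at least two distinct positions.

So the network has no cut vertex, and all its tensors are tame. Lemma 3.5 applies, and in particular
$$\mathbb E\operatorname{tr}(M^\circ)^{2r}=O(n)\qquad\text{for every fixed }r.\tag{10}$$
For $r=1$ this follows directly from $|M^\circ_{ab}|=O(J_{ab})$.

Two factors are *twins* if their $x$-legs are perfectly matched to each other by blocks of size two. A site is *reducible* if it is idle and its two neighboring factors are twins.

**Lemma 4.6.** A network with no reducible site has value $O(\delta n)$.

*Proof.* Call a network *negligible* if its value is $O(\delta n)$. We use two tests. In both, $\mathcal X$ is a short segment of the cycle, and the other nodes are partitioned into connected sets $\mathcal L$ and $\mathcal R$.

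*Test A.* Let $\mathcal X$ be a factor, possibly together with an adjacent active site. Each leg of $[\mathcal X]$ is a copy of one of the indices of the factor. Suppose the legs to $\mathcal L$ include copies of two different indices, and so do the legs to $\mathcal R$. Then each row and each column of the flattening determines a scope. It therefore has $O(1)$ nonzero entries, each at most $\delta$ in absolute value. By Lemma 3.5(3), the network is negligible.

*Test B.* Let $\mathcal X$ consist of two cubic factors and an idle site between them. Suppose each factor sends one leg to $\mathcal L$ and one to $\mathcal R$. The flattening has entries
$$F_{(a,a'),(c,c')}=\sum_b\mathbb Ew(b)\,T^{(3)}_{abc}\,T^{(3)}_{a'bc'}.$$
Write $F=F^=+F^{\ne}$, according to whether the two monomials lie in the same scope. Then $\|F^=\|_F^2=O(\sum_eJ_e^4)=O(\delta^2n)$.

Distinct scopes through $b$ share no other variable, so $F^{\ne}$ vanishes on rows with $a=a'$. By (S3), every other row has $\ell_1$ norm $O(\sum_bJ_{ab}J_{a'b})=O(\delta)$. The same holds for the columns, and hence
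$$\|F^{\ne}\|=O(\delta).\tag{11}$$
If the complement of $\mathcal X$ is connected, we apply Lemma 3.5(2) to $F^=$ and Lemma 3.5(3) to $F^{\ne}$. The network is then negligible.

In each case below, we specify the sides of all positions outside $\mathcal X$ and of some blocks. Every other block is adjacent to a position outside $\mathcal X$, and we put it on the same side as that position.

*Step 1: we may assume that every large factor has a twin.* Let $v$ be a large factor, and take $\mathcal X=\{v\}$.

Suppose a block $B$ contains two legs of $v$. Put $B$ in $\mathcal L$ and the rest of the cycle in $\mathcal R$. Test A applies.

Suppose instead that distinct blocks $B,B'$ at $v$ are adjacent to distinct positions $y,y'\ne v$ respectively. The cycle minus $v$ is a path. Cut it between $y$ and $y'$, and attach $B$ to the piece containing $y$ and $B'$ to the other piece. Each side receives a cycle leg and an $x$-leg of $v$, so Test A applies.

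Now suppose that neither case occurs at any large factor. Then the $x$-legs of $v$ lie in distinct blocks, and there are at least two of them. Each of these blocks is adjacent to exactly one other position, and this position $v'$ is the same for all of them. Since $v'$ meets at least two blocks, it is a large factor. The same reasoning at $v'$ shows that $v$ and $v'$ are twins.

*Step 2: we may assume that no block crosses a pair of large twins.* Large twins $v,v'$ divide the cycle into two open arcs. Suppose a block $B$ is adjacent to both arcs. Take $\mathcal X=\{v\}$. Put $v'$ and the blocks joining it to $v$ in $\mathcal L$. Put both arcs and $B$ in $\mathcal R$. Test A applies.

*Step 3: the shortest arc.* Choose a shortest arc $[y,y']$ of the cycle whose endpoints are distinct positions adjacent to a common block $B$. Let $v$ be the first active position after $y$ on this arc, and take $\mathcal X=[y,v]$. Since factors are active, $\mathcal X$ is either a factor and an adjacent active site, or two factors with an idle site between them.

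Suppose first that $v\ne y'$. Let $B'$ be a block at $v$. By minimality, every other position of $B'$ lies outside $[y,y']$. So $B'\neq B$, and the two blocks cross. By Steps 1 and 2, neither $y$ nor $v$ is a large factor.

Put $B$ and the arc $(v,y']$ in $\mathcal L$. Put $B'$ and the complement of $[y,y']$ in $\mathcal R$. Both sets are connected, and so is their union. The position $y$ sends its block leg to $\mathcal L$ and its outer cycle leg to $\mathcal R$. The position $v$ does the opposite. If one of $y,v$ is a site, each side receives the index of that site and one further index of the factor, so Test A applies. If both are factors, Test B applies.

Suppose now that $v=y'$. If either endpoint were a large factor, the endpoints would be twins and the site between them would be reducible. So neither is large. Put $B$ in $\mathcal L$ and the rest of the cycle in $\mathcal R$. Again $y$ and $v$ each send one leg to each side. If one of them is a site, Test A applies. If both are factors, then $B$ has a third position, since otherwise the site between them would be reducible. So the complement of $\mathcal X$ is connected, and Test B applies. ∎

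Summing over all the ways in which a site with weight $w$ can be reducible replaces $M^\circ wM^\circ$ by the deterministic matrix
$$\Psi(w)_{aa'}=\sum_{b\neq a,a'}\mathbb Ew(b)\sum_{S\supseteq\{a,b\}}\ \sum_{S'\supseteq\{a',b\}}T_ST_{S'}\sum_{\phi}\ \prod_{c\in S\setminus\{a,b\}}\Gamma_{c\,\phi(c)}.$$
Here $\phi$ ranges over the bijections $S\setminus\{a,b\}\to S'\setminus\{a',b\}$.

**Lemma 4.7.** $\|\Psi(w)\|=O(1)$ and $\|\Psi(w)-\mathrm{diag}(\eta(w))\|_F=O(\omega\sqrt n)$.

*Proof.* Let $F_p$ be the $n\times n^{p-1}$ flattening of $T^{(p)}$. Then
$$\Psi(w)=\sum_p\frac1{(p-2)!}\,F_p\big(\mathrm{diag}(\mathbb Ew)\otimes\Gamma^{\otimes(p-2)}\big)F_p^\top,$$
which gives the first claim.

The terms with $a=a'$ and $\phi$ the identity sum to $\mathrm{diag}(\eta(w))$. We split the remaining terms into four groups. Let $e\supseteq S$ and $e'\supseteq S'$ be the scopes.

*Other terms with $a=a'$.* Here $e=e'$, and some factor is an off-diagonal entry of $\Gamma$. By (9), each diagonal entry receives $O(\omega\sum_bJ_{ab}^2)=O(\omega)$.

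*Terms with $a\ne a'$ and $e=e'$.* These contribute $O(J_{aa'}^2)$ to entry $(a,a')$. The resulting matrix has Frobenius norm $O(\delta\sqrt n)$.

*Terms with $e\ne e'$ and $|S|=3$.* These form the matrix $F^{\ne}$ of Test B applied to $\Gamma$, viewed as a vector. By (11), the Frobenius norm is $O(\delta)\|\Gamma\|_F=O(\delta\sqrt n)$.

*Terms with $e\ne e'$ and $|S|\ge4$.* There are at least two factors from $\Gamma$, and all are off-diagonal. Bounding one of them by (9), the contribution to entry $(a,a')$ is
$$O(\omega)\sum_bJ_{ab}J_{a'b}\,G_{aba'},\qquad G_{aba'}=\sum_{c\in e\setminus b}\ \sum_{c'\in e'\setminus b}|\Gamma_{cc'}|.$$
We set $G_{aba'}=0$ if there are no such scopes. By Cauchy–Schwarz in $b$, the squared Frobenius norm is at most
$$O(\omega^2)\sum_{a',b}J_{a'b}^2\sum_aG_{aba'}^2.$$
For fixed $b$, each $c\ne b$ lies in at most one scope through $b$, and so occurs for at most $k$ values of $a$. Hence
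$$\sum_aG_{aba'}^2=O\Big(\max_{c'}\sum_c\Gamma_{cc'}^2\Big)=O(1).$$
The squared Frobenius norm is therefore $O(\omega^2n)$. ∎

*Proof of Proposition 4.5.* We first record a consequence of linearity. Fix $O(1)$ weights, including $x$. For a scope $e$, let $\kappa_e$ be the sum of the absolute values of their joint cumulants of order at most $2k$, over index tuples in $e$ that are not constant. Each such tuple lies in only one scope. Since the cumulant tensors are tame,
$$\sum_e\kappa_e^2=O(n).\tag{12}$$

*Moments of $M^\circ$.* We prove by induction on $\ell$ that, for all weights,
$$\mathbb E\operatorname{tr}(w_1M^\circ\cdots w_\ell M^\circ)=\tau(w_1s\cdots w_\ell s)+O(\omega n).\tag{13}$$
For $\ell=0$ we read this as $\mathbb E\operatorname{tr}w=\tau(w)$, which holds by definition. For $\ell=1$ both sides vanish.

For $\ell=2$ the left side is $\sum_{a,b}\mathbb E[w_1(a)w_2(b)(M^\circ_{ab})^2]$. Apply (W3). The partitions in which each block involves a single coordinate contribute
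$$\sum_{a,b}V_{ab}\,\mathbb Ew_1(a)\,\mathbb Ew_2(b)=\tau(w_1sw_2s).$$
The others contribute $O(\sum_eJ_e^2\kappa_e)$. This is $O(\delta n)$ by (12) and Cauchy–Schwarz.

Let $\ell\ge3$. By Lemma 4.6 we may keep only the networks with a reducible site. Two consecutive sites cannot both be reducible. By inclusion–exclusion, the left side of (13) equals
$$\sum_{I}(-1)^{|I|+1}\,\mathbb E\operatorname{tr}\mathcal W_I+O(\delta n).$$
Here $I$ ranges over the nonempty sets of sites with no two cyclically consecutive. The cyclic word $\mathcal W_I$ has $\Psi(w_i)$ in place of $M^\circ w_iM^\circ$ for each $i\in I$.

Replace the matrices $\Psi(w_i)$ by $\eta(w_i)$, one at a time. By (10) and Hölder's inequality for Schatten norms, the rest of the word has expected Frobenius norm $O(\sqrt n)$. So by Lemma 4.7 each replacement costs $O(\omega n)$. Each $\eta(w_i)$ is a weight, and the induction hypothesis applies to the resulting shorter words.

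The right side of (13) satisfies the same inclusion–exclusion identity, with no error. Indeed, every noncrossing pairing has a chord that cuts off a single site $i$. In (2), such a chord replaces $sw_is$ by $\eta(w_i)$. This proves (13).

*Removing the Wick ordering.* By (W1) and $\mathbb Ex=0$, we have $|M_{ab}-M^\circ_{ab}|=O(\delta\kappa_e)$ for $a,b\in e$. So (12) gives $\|M-M^\circ\|_F^2=O(\delta^2n)$.

*Clipping.* Obtain $\bar M$ from $M^\circ$ by clipping its eigenvalues to $[-4\sqrt k,4\sqrt k]$. For every fixed $r\geq 1$, (13) and $\|s\|\le2\sqrt k$ give
$$\mathbb E\|M^\circ-\bar M\|_F^2\le(4\sqrt k)^{2-2r}\,\mathbb E\operatorname{tr}(M^\circ)^{2r}\le16k\,4^{-r}n+O(\omega n).$$
Letting $\omega\to0$ and then $r\to\infty$ shows that the left side is $o(n)$. Finally, replace $M^\circ$ by $\bar M$ in (13), one occurrence at a time. By (10), Hölder and Cauchy–Schwarz, each replacement costs $o(n)$. ∎

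### 4.4 The value of the program

*Proof of Lemma 4.2.* We construct a solution in the semicircular model, transfer it to $\bar M$, and then repair the constraints.

**A solution in the model.** Write $r=r_j$ and $\rho=1/r$. By (4), $r^2=\eta(u^2)$, and by (6), $\rho$ is a weight. Put $\gamma=\rho\,\eta(u\rho)\,u$. Define polynomials in $s$ by
$$N_{-1}=0,\qquad N_0=1,\qquad N_{i+1}=\rho su\,N_i-\gamma N_{i-1}.\tag{14}$$
These are weighted nonbacktracking polynomials, and $\gamma$ plays the role of the Onsager correction.

Let $\mathfrak b=\rho\,\mathfrak au$ and $\mathfrak c=\rho\,\mathfrak a^*u$. Then $\rho su=\mathfrak b+\mathfrak c$. By (1), $\mathfrak{cb}=\gamma$ and $\mathfrak{cc}^*=\rho^2\eta(u^2)=1$. Induction on $i$ gives
$$N_i=\sum_{l=0}^i\mathfrak b^l\mathfrak c^{\,i-l}.$$
Since $\mathfrak b^*$ annihilates $\mathcal F_0$, the operator $N_i^*$ acts on $\mathcal F_0$ as $(\mathfrak c^*)^i$. This is an isometry into $\mathcal F_i$. Therefore, for every bounded random vector $w$,
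$$\tau(wN_iN_{i'}^*)=\tau(w)\,\mathbf 1[i=i'].\tag{15}$$

Let $R=\lceil1/\varepsilon\rceil$ and $Q=R^{-1/2}\sum_{i=0}^{R-1}N_i$. By (14),
$$usu\,N_i=ur\,(N_{i+1}+\gamma N_{i-1}).$$
Since $V$ is symmetric,
$$\tau(ur\gamma)=\tau(u^2\,\eta(u\rho))=\tau(\eta(u^2)\,u\rho)=\tau(ur).$$
Combining these with (15) gives
$$\tau(usu\,QQ^*)=2\Big(1-\frac1R\Big)\tau(ur)=2\Big(1-\frac1R\Big)\sum_a\mu_j^a\,r_j(a).\tag{16}$$

**Transfer to matrices.** Let $\Sigma^\circ=Q(\bar M)Q(\bar M)^\top\succeq0$. Its operator norm is at most a constant $L_0$ determined by $R$, $k$ and the bounds on $u$ and $\rho$. None of these depends on $L$, so we may set $L=L_0+1+2/\varepsilon$. By Proposition 4.5 and (16),
$$\mathbb E\langle A_j,\Sigma^\circ\rangle=2\Big(1-\frac1R\Big)\sum_a\mu_j^a\,r_j(a)+o(n).\tag{17}$$

**The entries of $\Sigma^\circ$.** We claim that
$$\mathbb E\sum_{a,b}(\Sigma^\circ-I)_{ab}^4=o(n).\tag{18}$$
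Let $P=QQ^*-1$, $\zeta=\psi(g)$ and $\zeta'=\psi(g')$. The vectors $\zeta,\zeta'$ are weights with independent centered entries, and they are independent of the walk. Averaging over them shows that the expected trace of
$$\zeta P\,\zeta'P\,\zeta P\,\zeta'P,$$
evaluated at $\bar M$, is $(\mathbb E\zeta_1^2)^2$ times the left side of (18). By Proposition 4.5, it suffices to show that $\tau$ of this expression is zero.

In (2), a face that contains exactly one $\zeta$, or exactly one $\zeta'$, contributes a factor $0$. So the two copies of $\zeta$ must share a face, and so must the two copies of $\zeta'$. These four letters alternate around the circle, so no chord separates one pair from the other. Hence all four lie in one face, and every chord has both ends in the same copy of $P$.

Summing over the pairings inside a copy of $P$ replaces it by the $\mathcal F_0$-component of $P\mathbf 1$. This component vanishes, because (15) gives $\tau(wP)=0$ for all $w$. This proves (18).

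**Repairing the constraints.** Call a row of $\Sigma^\circ-I$ *bad* if it has an entry larger than $\theta_j$ in absolute value. By (18), the expected number of bad rows is $\theta_j^{-4}o(n)$. Let $\Pi$ be the coordinate projection onto the other rows. Let $\Sigma'$ have unit diagonal and agree with $(1-\varepsilon)\Pi\Sigma^\circ\Pi$ off the diagonal.

Since $\theta_j\le\varepsilon/2$, the difference $\Sigma'-(1-\varepsilon)\Pi\Sigma^\circ\Pi$ is diagonal with entries in $[\varepsilon/2,1]$. So $\Sigma'$ is feasible, and $\|\Sigma'\|_F^2\le Ln$. Since $\Sigma_j$ is optimal and $A_j$ has zero diagonal,
$$\langle A_j,\Sigma_j\rangle\ \ge\ \langle A_j,\Sigma'\rangle-\varepsilon n=(1-\varepsilon)\langle A_j,\Pi\Sigma^\circ\Pi\rangle-\varepsilon n.$$

Now $\|A_j\|_F=O(\sqrt n)$, and $\|\Sigma^\circ-\Pi\Sigma^\circ\Pi\|_F^2$ is at most $2L_0^2$ times the number of bad rows. So removing $\Pi$ changes the expectation by $\theta_j^{-2}o(n)$. By (17) and (6),
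$$\mathbb E\langle A_j,\Sigma_j\rangle\ \ge\ 2\sum_a\mu_j^a\,r_j(a)-O_k(\varepsilon)n-\theta_j^{-2}o(n).$$
The last term is at most $\varepsilon n$ once $\omega$ is small enough in terms of $k$, $\varepsilon$ and $\theta_j$. ∎

### 4.5 Constraint satisfaction

*Proof of Corollary 1.4.* Let $m$ be the number of constraints, and let $d_a\ge1$ be the degree of $a$. Apply Theorem 1.3, with accuracy $\varepsilon'=\varepsilon/(4k)$, to $H=D^{-1/2}\sum_es_ex^e$. For large $D$ this instance is $\delta$-spread, and
$$\mathrm{ALG}(\xi_a)=\frac{2c_k}{k}\sqrt{\frac{d_a}{D}}\ \ge\ \frac{2c_kd_a}{kD}.$$
The satisfied fraction is
$$\frac12+\frac{\sqrt D\,H(x)}{2m}\ \ge\ \frac12+\frac{1}{\sqrt D}\Big(c_k-\varepsilon'\,\frac{nD}{2m}\Big).$$
This proves the corollary when $nD\le8km$. We reduce the general case to this one by merging variables across copies of the instance.

Take $N=C(nD)^4$ disjoint copies, where $C$ is a large constant. For each $a$, put $h_a=\lfloor D/d_a\rfloor$. Partition the $N$ copies of $a$ at random into $\lceil N/h_a\rceil$ groups of size at most $h_a$, and merge each group into one variable. Degrees remain at most $D$, and there are at most $4Nkm/D$ variables.

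Consider the bipartite incidence graph between copies and groups. Its expected number of cycles of length at most $8$ is $O((nD)^4)$. Delete one copy from each such cycle. With probability at least $\frac12$, at least $N/2$ copies remain, and the merged instance then satisfies the required inequality.

The merged instance is linear, since two copies share at most one variable. Two merged variables in a common copy have only their common neighbors from that copy. Any other two have at most one common neighbor. So the first case applies. The resulting assignment induces an assignment on each remaining copy, and the best of these does at least as well as the average. ∎

*Proof of Corollary 1.5.* Let $f_e$ be the constraint on scope $e$, and put $H=D^{-1/2}\sum_e(f_e-\mathbb Ef)$. Under the hypotheses this is a $\delta$-spread linear instance. Negations do not change squared Fourier coefficients, so $\xi_a=\xi_f/k$ for every $a$. There are $m=nD/k$ constraints, and the satisfied fraction is $\mathbb Ef+\sqrt D\,H(x)/m$. Now apply Theorem 1.3 with accuracy $\varepsilon/\sqrt k$. ∎

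## Appendix A. Poincaré inequalities and cumulants

*Proof of Lemma 4.4.* Let $y=(z_0,\dots,z_{i-1})$. We first show that $G(y)=\Sigma_i^{1/2}$ is $O(1)$-Lipschitz from the Euclidean norm to the Frobenius norm.

The vectors $x_i$ and $u_i$ are bounded, coordinatewise Lipschitz functions of $y$. For $a,b\in e$, the $(a,b)$ entry of the Hessian depends only on the coordinates in $e$. On the cube, this entry and its derivatives are $O(J_e)$. By (S1), for $x,x'$ in the cube,
$$\|\nabla^2H(x)-\nabla^2H(x')\|_F^2=O\Big(\sum_eJ_e^2\sum_{c\in e}(x_c-x'_c)^2\Big)=O(\|x-x'\|_2^2).$$
The rows of the Hessian have norm $O(1)$, so $A_i$ is also $O(1)$-Lipschitz in $y$.

The matrix $\Sigma_i$ is the Frobenius projection of $\frac L{2\varepsilon}A_i$ onto a fixed convex set. This projection is $1$-Lipschitz, whatever the value of $\theta_i$. Finally, if $\Sigma,\Sigma'\succeq L^{-1}I$, then $X=\Sigma^{1/2}-\Sigma'^{1/2}$ solves $\Sigma^{1/2}X+X\Sigma'^{1/2}=\Sigma-\Sigma'$. Hence $\|X\|_F\le\frac{\sqrt L}2\|\Sigma-\Sigma'\|_F$. So $G$ is $C_1$-Lipschitz for some $C_1=O(1)$, and $\|G\|\le\sqrt L$.

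Suppose now that $y$ has a density and Poincaré constant $C$. Write $z_i=G(y)h$, where $h$ is an independent standard Gaussian vector. Since $G$ is invertible, $(y,z_i)$ has a density. By mollification it suffices to consider smooth Lipschitz test functions $f$. Put $F(y)=\mathbb E_hf(y,G(y)h)$. The Gaussian Poincaré inequality gives
$$\operatorname{Var}f=\mathbb E\operatorname{Var}(f\mid y)+\operatorname{Var}F\ \le\ L\,\mathbb E\|\nabla_zf\|_2^2+C\,\mathbb E\|\nabla F\|_2^2.$$
For almost every $y$ and every unit vector $v$,
$$\partial_vF=\mathbb E_h\langle\nabla_yf,v\rangle+\big\langle\partial_vG,\ \mathbb E_h[\nabla_zf\,h^\top]\big\rangle.$$
The coordinates of $h$ are orthonormal in $L^2$, so Bessel's inequality gives
$$\|\mathbb E_h[\nabla_zf\,h^\top]\|_F^2\le\mathbb E_h\|\nabla_zf\|_2^2 .$$
Hence $\|\nabla F\|_2^2\le(1+C_1^2)\,\mathbb E_h\|\nabla f\|_2^2$. So $(y,z_i)$ has Poincaré constant $L+C(1+C_1^2)$.

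We apply this at most $K+2$ times, starting from the empty history and taking $G=I$ for $g$ and $g'$. ∎

*Proof of Lemma 3.4.* For $I\subseteq[r]$, let $W_I$ be the tensor of Wick products of $(y^i)_{i\in I}$. We claim that for every deterministic tensor $A$ of the same shape,
$$\mathbb E\langle A,W_I\rangle^2=O(\|A\|_F^2).\tag{19}$$
This is trivial for $I=\emptyset$. Otherwise $\langle A,W_I\rangle$ is centered, by (W2). Its derivative in $y^i(a)$ is $\langle A_{i\to a},W_{I\setminus i}\rangle$, where $A_{i\to a}$ is the slice of $A$ with leg $i$ fixed to $a$. The Poincaré inequality and the chain rule give
$$\mathbb E\langle A,W_I\rangle^2=O(1)\sum_{i\in I}\sum_a\mathbb E\langle A_{i\to a},W_{I\setminus i}\rangle^2.$$
Since $\sum_a\|A_{i\to a}\|_F^2=\|A\|_F^2$, the claim follows by induction on $|I|$.

Now split $[r]$ into nonempty sets $I$ and $I'$. By (19) and Cauchy–Schwarz, the matrix $\mathbb E[W_IW_{I'}^\top]$ has operator norm $O(1)$. By (W3), this matrix is a sum over the partitions of $[r]$ whose blocks all meet both $I$ and $I'$.

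The partition with one block gives the flattening of $\kappa(y^1,\dots,y^r)$ between $I$ and $I'$. Every other partition gives a tensor product of flattenings of cumulants of lower order. These have norm $O(1)$, by induction on $r$. Subtracting them proves the lemma. ∎

## Appendix B. Discretizing a control

*Proof of Lemma 3.3.* In this proof, $\|\cdot\|$ is the norm of $L^2(dt\times\mathbb P)$. Realize the inputs of a $K$-step control as $z_j=\sqrt K(B_{(j+1)/K}-B_{j/K})$, and view $u$ as the step process $t\mapsto u_{\lfloor Kt\rfloor}$. It suffices to arrange that $\|u-\sigma\|\to0$. The limits for $\mu_j$ and $\nu_j$ then follow from Cauchy–Schwarz. The limit for $q_j$ follows from $q_j=\mathbb E\psi(z_0)^2\cdot K^{-1}\sum_{i<j}\nu_i$.

Fix $0<\beta<\frac14$. The martingale $Y_t=\int_0^t\sigma\,dB$ stays in $[-1,1]$, since its terminal value lies there. Choose a step process $\sigma'$ on a dyadic grid with $\|\sigma'-\sigma\|\le\beta^2$, whose value on each interval is a bounded Lipschitz function of the earlier grid increments. Such processes are dense among square-integrable progressively measurable processes. The process $\sigma'$ keeps this form on every finer dyadic grid.

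For a large power of two $K$, let
$$X_j'=(1-2\beta)\,K^{-1/2}\sum_{i<j}\sigma'_{i/K}\,\psi(z_i).$$
The martingale $X'_j-(1-2\beta)Y_{j/K}$ has $L^2$ norm at most
$$\beta^2+\|\sigma'\|_\infty\big(\mathbb E(\psi(z_0)-z_0)^2\big)^{1/2}.$$
For large $K$ this is at most $2\beta^2$. Let $\mathcal E$ be the event that this martingale ever exceeds $\beta$ in absolute value. By Doob's inequality, $\mathbb P(\mathcal E)\le4\beta^2$. Outside $\mathcal E$, we have $|X'_j|\le1-\beta$ for all $j$.

Let $\chi:\mathbb R\to[0,1]$ be Lipschitz, with $\chi(y)=1$ for $|y|\le1-\beta$ and $\chi(y)=0$ for $|y|\ge1-\beta/2$. Define recursively
$$u_j=(1-2\beta)\,\sigma'_{j/K}\,\chi(X_j),$$
with $X_j$ as in Definition 3.2. Each $u_j$ is bounded and Lipschitz. For large $K$, the steps of $X$ have size at most $\|\sigma'\|_\infty K^{-1/4}\le\beta/2$, so $X$ never leaves $[-1,1]$. Thus $u$ is a $K$-step control.

Outside $\mathcal E$ we have $X=X'$, and so $u=(1-2\beta)\sigma'$. Therefore
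$$\|u-\sigma\|\le\beta^2+2\beta+2\|\sigma\mathbf 1_{\mathcal E}\|.$$
Since $\sigma$ is square-integrable and $\mathbb P(\mathcal E)\le4\beta^2$, the right side tends to $0$ with $\beta$, uniformly in large $K$. Letting $\beta\to0$ slowly as $K\to\infty$ completes the proof. ∎
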